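\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}

\begin{document}

\begin{center}\Large\bf
Non-intersecting Brownian motions in an ergodic medium:\\
limit shapes, local statistics and pinning
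\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider $n$ non-intersecting Brownian bridges with arbitrary starting points and endpoints, in a bounded stationary ergodic potential that varies on the scale of the distance between the paths. For almost every potential the paths have a deterministic limit shape. It minimizes a strictly convex action, which is an explicit transform of the density of states of the associated Schr\"odinger operator. Near almost every point of the limit shape we identify the local statistics, in the mean over the location. They are determinantal, and the kernel is an integral of a product of Weyl solutions up to a complex energy. If the Lyapunov exponent is positive, then already for one starting point and one endpoint the paths are at rest on a set of positive area, where the kernel is a spectral projection.
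\end{abstract}

\section{Introduction}

In 1959 Karlin and McGregor \cite{KM} showed that one-dimensional diffusions which are conditioned not to meet are governed by a determinant of transition densities. For Brownian motions with $p$ starting points and $q$ endpoints, Daems and Kuijlaars \cite{DK} identified the resulting correlation kernel with the Christoffel-Darboux kernel of multiple orthogonal polynomials of mixed type. They conjectured that a large number of paths fill a deterministic region, inside which the sine kernel appears. They also pointed out that the determinantal structure is present for every continuous strong Markov process. This raises the question of what the large $n$ picture is for such processes.

Much is known in the Gaussian case. The action that governs the limit shape was found by Matytsin \cite{Mat} and established by Guionnet and Zeitouni \cite{GZ}. The Riemann-Hilbert problem of \cite{DK} was analyzed for $p=q=2$ in \cite{DKV} and at low temperature in \cite{DeK}. Under regularity assumptions on the limit shape, the edge was treated by Huang \cite{Hu} and the bulk by Aggarwal and Huang \cite{AH}. A matrix model was given by Kosmakov \cite{Kos}.

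For lattice paths with periodic weights there is the variational principle of \cite{CKP,KOS}, and the local statistics of uniform lozenge tilings of general domains were found in \cite{Agg}. Less is known in the presence of disorder. Certain random weights on the Aztec diamond are treated in \cite{BPZ}. Closest to our subject is the work of Moulard and Toninelli \cite{MT} on dimers with layered disorder. They express the free energy on the torus through Lyapunov exponents, study the correlations, and predict an effect on limit shapes. In physics, non-intersecting paths in a static random potential model flux lines among columnar defects. Nelson and Vinokur \cite{NV} and Hatano and Nelson \cite{HN} predicted a phase in which the lines refuse to tilt, the Bose glass.

In this paper we determine the limit shape and the bulk statistics for all $p$ and $q$, and for more general boundary data, in an arbitrary bounded stationary ergodic potential $V$. It may be periodic, quasi-periodic or random, and it need not be small or mixing. The answer is expressed through the operator $H=-d^2/dx^2+V$. To a density $\rho$ and a current $j$ of paths we attach the complex energy $E$ with
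\[ \Im E=\pi|j|,\qquad k(E)=\rho, \]
where $k$ is the harmonic extension of the integrated density of states. This number gives both the action and the kernel $K_E$ that replaces the sine kernel. See Table \ref{table}. The definitions and the three theorems are in section 2.

\begin{table}[ht]
\begin{center}
\begin{tabular}{|p{3.4cm}|p{3.6cm}|p{4.2cm}|}\hline
Medium & Kernel where the paths move & Kernel where the paths are at rest\\ \hline\hline
$V=0$ & sine kernel & sine kernel\\ \hline
periodic & integral of Bloch waves & spectral projection of $H$\\ \hline
positive Lyapunov exponent & integral of Weyl solutions & spectral projection of $H$, on a set of positive area already for $p=q=1$\\ \hline
\end{tabular}
\end{center}
\caption{Bulk kernels for non-intersecting Brownian motions in a medium.}\label{table}
\end{table}

As in \cite{CKP}, the proof cuts the system into small cells. Each cell is compared with a stationary process on a circle, which we study in section 3. That process is the Fermi sea of Hatano and Nelson, and we locate its spectrum in the spirit of Goldsheid and Khoruzhenko \cite{GK}. Its generator is far from normal. The main new tool is a resolvent bound along the vertical line through $E$ (Lemma \ref{lem:kernel}), with constants that do not depend on the sample of the medium. It yields concentration of local statistics at a speed equal to the area. The estimate for one cell is in section 4, and the theorems are proved in sections 5, 6 and 7.

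The local statistics are obtained at a single time, and in the mean over a small macroscopic neighborhood. We do not treat edges or cusps.

\section{Non-intersecting Brownian motions in a medium}

\subsection{The model}

Let $V$ be a measurable stationary ergodic process on $\R$ with $0\le V\le V_0$. Brownian motion has generator $d^2/dx^2$ and transition density $p_t(x,y)=(4\pi t)^{-1/2}e^{-(x-y)^2/4t}$.

For increasing vectors $x,y\in\R^m$, let $W_t^V(x,y;\cdot)$ be the law of $m$ independent bridges $x_i(\cdot)$ from $x_i$ to $y_i$ in time $t$, multiplied by
\[ \prod_i p_t(x_i,y_i)\cdot 1_{\{\text{no intersection}\}}\cdot\exp\Big(-\sum_i\int_0^tV(x_i(s))\,ds\Big). \]
Its mass is $Z^V_t(x,y)=\det\big(e^{-tH}(x_i,y_j)\big)$. The measure $Q_x=\int W^V_t(x,y;\cdot)\,dy$ is Wiener measure multiplied by a factor in $[0,1]$.

A \emph{profile} is a non-decreasing function in $L^1(0,1)$. We identify a vector $y_1\le\dots\le y_n$ with the profile $\alpha\mapsto y_{\lceil n\alpha\rceil}$. Fix $T>0$ and uniformly bounded ordered vectors $a^n,b^n\in\R^n$ that converge to profiles $a,b$. Entries may coincide. The setting of \cite{DK} is that $a^n$ takes $p$ values and $b^n$ takes $q$ values.

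Let $\mathbb P_n^0$ be the law of $n$ non-intersecting Brownian bridges from $na^n$ to $nb^n$ in time $nT$. We study
\begin{equation}\label{model}
d\mathbb P_n=\frac1{\mathcal Z_n}\exp\Big(-\sum_{i=1}^n\int_0^{nT}V(x_i(s))\,ds\Big)d\mathbb P_n^0,
\qquad X_n(t,\alpha)=\frac{x_{\lceil n\alpha\rceil}(nt)}n ,
\end{equation}
for a fixed sample of $V$. Neighboring paths are at a distance of order one.

\begin{remark}
The model includes non-intersecting bridges of a diffusion with generator $d^2/dx^2+f(x)\,d/dx$, where $f$ is stationary and ergodic and $f,f'$ are bounded. By Girsanov's formula one takes $V=f^2/4+f'/2+\text{const}$.
\end{remark}

\subsection{The Floquet exponent}

Consider any potential with values in $[0,V_0]$. For $z\notin[0,\infty)$ let $\psi_\pm(x,z)$ be the solutions of $H\psi=z\psi$ that decay at $\pm\infty$, and put
\[ R(x,y;z)=\frac{\psi_+(x,z)\psi_-(y,z)}{\psi_+\psi_-'-\psi_+'\psi_-},\qquad S(x,y;z)=R(y,x;z)-R(x,y;z). \]
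The Green function $G(x,y;z)$ is symmetric and equals $R(x,y;z)$ for $x\ge y$. The function $S(\cdot,y;z)$ is the solution with value $0$ and derivative $1$ at $y$, and it is entire in $z$.

We use the standard Combes-Thomas bounds. If $\Re z$ is bounded above and $z$ stays away from $[0,\infty)$, then, uniformly in the potential,
\begin{equation}\label{CT}
|G(x,x;z)|\ge c|z|^{-1/2},\qquad |G(x,y;z)|\le C|z|^{-1/2}e^{-c|z|^{1/2}|x-y|}.
\end{equation}
For $z$ in a compact set, $\psi_\pm'/\psi_\pm$ is bounded. Changing the potential, or imposing a Dirichlet condition, at distance $r$ changes $G$ and $\psi_\pm'/\psi_\pm$ by $O(e^{-cr})$. We call this last fact \emph{locality}.

Let $k(\lambda)$ be the integrated density of states of the ergodic operator $H$. It is continuous, and $k_0(\lambda-V_0)\le k(\lambda)\le k_0(\lambda)$ with $k_0(\lambda)=\sqrt{\lambda_+}/\pi$. The Floquet exponent is
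\begin{equation}\label{w}
w(z)=-\sqrt{-z}+\int\frac{k(\lambda)-k_0(\lambda)}{\lambda-z}\,d\lambda,\qquad\text{so that}\quad w'(z)=\int\frac{dk(\lambda)}{\lambda-z}.
\end{equation}
By \cite{JM,Kot}, see also \cite{PF}, the stationary processes $\psi_-'/\psi_-$ and $G(x,x;z)$ have means $-w(z)$ and $w'(z)$.

For $\Im z>0$ we write $w=-\gamma+i\pi k$. Then $\gamma>0$ is the Lyapunov exponent, and $k(z)$ is the Poisson integral of $k(\lambda)$. With $z=u+i\omega$ we have
\begin{equation}\label{CR}
\partial_\omega\gamma=\pi\,\partial_uk=\Im w'>0 .
\end{equation}
For real $u$ we put $\gamma(u)=\gamma(u+i0)$.

\begin{definition}
A sequence of potentials $V_m$ with values in $[0,V_0]$ is \emph{typical} if for all $\alpha\in\R$ and $z\notin[0,\infty)$, as $m\to\infty$,
\[ \frac1m\int_0^{\alpha m}\frac{\psi_-'}{\psi_-}\,dx\to-\alpha w(z),\qquad \frac1m\int_0^{\alpha m}G(x,x;z)\,dx\to\alpha w'(z). \]
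\end{definition}

It suffices to check countably many $\alpha$ and $z$, and the convergence is then locally uniform. The notion is invariant under $x\mapsto-x$, because $\psi_+\psi_-$ is a multiple of $G(x,x;z)$, which has a bounded logarithm. By the ergodic theorem, almost every sample $V$ has the property that $V(y_m+\cdot)$ is typical whenever $y_m=O(m)$. We fix such a sample for the rest of the paper.

\subsection{The action and the kernel}

Put $\Phi(z)=\frac1\pi\Im\int_{-1}^zw(\zeta)\,d\zeta$ for $\Im z\ge0$. Thus $\partial_u\Phi=k$ and $\partial_\omega\Phi=-\gamma/\pi$.

\begin{definition}
For a spacing $d>0$ and a velocity $v\in\R$ let
\begin{equation}\label{L}
\cL(d,v)=\max_{u\in\R}\Big[u-d\,\Phi\big(u+i\pi|v|/d\big)\Big],\qquad \cL(0,v)=+\infty .
\end{equation}
The maximizers are the solutions of $k(u+i\pi|v|/d)=1/d$. There is exactly one if $v\ne0$, and if $v=0$ we take the smallest. We put $E(d,v)=u+i\pi|v|/d$.
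\end{definition}

For $V=0$ we have $\Phi_0(z)=\frac2{3\pi}\Re z^{3/2}$ and $E=(\pi/d+i|v|/2)^2$. This gives Matytsin's Lagrangian $\cL_0(d,v)=\pi^2/(3d^2)+v^2/4$.

\begin{lemma}\label{lem:L}
\begin{enumerate}
\item[\rm(a)] $\cL_0\le\cL\le\cL_0+V_0$.
\item[\rm(b)] $\cL$ is strictly convex on $(0,\infty)\times\R$, even in $v$, and non-increasing in $d$.
\item[\rm(c)] For $v>0$ it is smooth, and $\partial_v\cL(d,v)=\gamma(E(d,v))\ge\gamma(E(d,0))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The $u$-derivatives of $\Phi_0(z-V_0)$, $\Phi(z)$, $\Phi_0(z)$ are in increasing order. By (\ref{w}) the differences of these functions tend to $0$ as $u\to-\infty$. So the functions are in increasing order too, and (a) follows.

(b) By (\ref{CR}) and $\gamma>0$, the function $j\mapsto-\Phi(u+i\pi|j|)$ is strictly convex. Hence for fixed $u$ the bracket in (\ref{L}) is convex in $(d,v)$, and it is affine on a segment only if $v/d$ is constant there. In particular $\cL$ is convex.

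Suppose that $\cL$ is affine on a segment, and let $u$ be a maximizer at the midpoint. The bracket with this $u$ must then equal $\cL$ on the whole segment. So $v/d$ is constant, and so is $1/d=k(u+i\pi|v|/d)$. The segment is therefore a point. Finally, $\cL$ is convex in $d$ and bounded as $d\to\infty$, so it is non-increasing.

(c) The equality follows by differentiating (\ref{L}). Taking $u=E(d,0)$ in (\ref{L}) gives $\cL(d,v)\ge\cL(d,0)+v\gamma(u)$. The inequality follows by convexity.
\end{proof}

\begin{definition}
For $\Im E>0$ let
\begin{equation}\label{KE}
K_E(x,y)=\frac1{2\pi i}\int_{\overline E}^{E}R(x,y;z)\,dz,
\end{equation}
along a path that avoids $[0,\infty)$. For real $E$ let $K_E$ be the kernel of the projection $1_{(-\infty,E]}(H)$.
\end{definition}

For $V=0$ and $E=E(d,v)$ this is $e^{-|v|(x-y)/2}\,\frac{\sin(\pi(x-y)/d)}{\pi(x-y)}$, which is the sine kernel up to conjugation.

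\subsection{Statement of results}

We equip the continuous maps from $[0,T]$ to profiles with the norm $\|X\|=\sup_t\|X(t)\|_{L^1}$. Let $\cX$ consist of those with $X(0)=a$ and $X(T)=b$. The action is
\[ \mathcal S_{t_1,t_2}(X)=\int_{t_1}^{t_2}\!\!\int_0^1\cL(\partial_\alpha X,\partial_tX)\,d\alpha\,dt \]
if the distribution $\partial_tX$ is in $L^2$ on this rectangle, and $+\infty$ otherwise. Here $\partial_\alpha X$ is the pointwise derivative, so that gaps between groups of paths cost nothing.

If many paths start at one point, the action diverges at $t=0$, and we have to renormalize it. We use the following theorem of Guionnet and Zeitouni \cite{GZ}. If uniformly bounded vectors $a^n,Y^n$, viewed as diagonal matrices, converge to profiles $a,Y$, then
\[ \mathcal I(a,Y)=\lim_{n\to\infty}n^{-2}\log\int_{U(n)}e^{n\Tr(a^nUY^nU^*)}\,dU \]
exists and depends only on $a$ and $Y$. The expression under the limit is $\|a^n\|_\infty$-Lipschitz in $Y^n\in L^1$, so convergence $Y^n\to Y$ in $L^1$ suffices. For $0<\tau<T/2$ we put
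\begin{align*}
B_\tau(a,Y)&=\frac1{4\tau}\int_0^1Y^2-\iint_{\alpha<\alpha'}\log\big(Y(\alpha')-Y(\alpha)\big)-\mathcal I\Big(a,\frac Y{2\tau}\Big),\\
S_\tau(X)&=B_\tau(a,X(\tau))+\mathcal S_{\tau,T-\tau}(X)+B_\tau(b,X(T-\tau)),\\
I(X)&=\limsup_{\tau\to0}\big(S_\tau(X)-\inf_{\cX}S_\tau\big),
\end{align*}
with $B_\tau=+\infty$ if $Y\notin L^2$. The boundary terms do not depend on $V$. We write $S_\tau^0$ for $S_\tau$ in the case $V=0$.

\begin{theorem}\label{thm:shape}
There is a unique $X_*\in\cX$ with $I(X_*)=0$. For $0<t_1<t_2<T$ it has finite action on $[t_1,t_2]$, and it minimizes this action given its values at $t_1$ and $t_2$. For almost every $V$ and every $\varepsilon>0$,
\[ \limsup_{n\to\infty}n^{-2}\log\mathbb P_n\big(\|X_n-X_*\|\ge\varepsilon\big)<0 . \]
Moreover $-n^{-2}\log\mathcal Z_n$ converges to $\lim_{\tau\to0}(\inf S_\tau-\inf S_\tau^0)$.
\end{theorem}

We call $(t_0,\alpha_0)\in(0,T)\times(0,1)$ a \emph{regular point with slope $(d,v)$} if $X_*(t_0,\cdot)$ has derivative $d>0$ at $\alpha_0$, and $(t_0,\alpha_0)$ is a Lebesgue point of $\partial_tX_*$ and of $\cL(\partial_\alpha X_*,\partial_tX_*)$, with values $v$ and $\cL(d,v)$. Almost every point is regular.

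Fix a continuous function $\varphi\ge0$ with support in $[-R_0,R_0]$. We compare Laplace functionals, and put
\[ M(t,x)=\exp\Big(-\sum_i\varphi(x_i(t)-x)\Big),\qquad F_E(x)=\det\big(I+(e^{-\varphi(\cdot-x)}-1)K_E\big). \]
The Fredholm determinant $F_E(x)$ is the Laplace functional of a determinantal point process with kernel $K_E$. For non-real $E$, the existence of that process follows from Lemma \ref{lem:kernel} below.

\begin{theorem}\label{thm:local}
For almost every $V$ the following holds, for every $\varphi$ and every regular point $(t_0,\alpha_0)$. Let $(d,v)$ be its slope, $E=E(d,v)$ and $\xi_0=X_*(t_0,\alpha_0)$. Then
\[ \lim_{r\to0}\ \limsup_{n\to\infty}\ \frac1{r^2}\iint_{|t-t_0|<r,\ |\xi-\xi_0|<r}\big|\mathbb E_nM(nt,n\xi)-F_E(n\xi)\big|\,dt\,d\xi=0 . \]
\end{theorem}

The absolute value is inside the integral. So at most locations the point process is close to the determinantal process built from the medium at that location.

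\begin{theorem}\label{thm:pin}
Let $a=b=0$. Suppose that $\gamma$ is bounded below by a positive constant on every bounded interval of $\R$. Then for every $s>0$ the set
\[ \{(t,\alpha):\ |t-T/2|<s,\ \partial_tX_*(t,\alpha)=0\} \]
has positive area.
\end{theorem}

The hypothesis is the usual signature of Anderson localization, see \cite{PF} for examples. By Theorem \ref{thm:local}, the kernel on this set is a spectral projection of $H$. For $V=0$ the limiting paths are arcs of ellipses, and the set has area zero.

\begin{remark}
Where $X_*$ is smooth and $\partial_tX_*>0$, regard $E$ as a function of $(t,\xi)$. The Euler-Lagrange equation and the conservation of paths are then the real and imaginary parts of $\partial_tw(E)+\partial_\xi E=0$. This is a complex Burgers equation as in \cite{Mat,KO}, with the graph of $w$ in the role of the spectral curve. We do not use it.
\end{remark}

\section{The model on a circle}

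\subsection{Two product formulas}

Let $\cA=\{y_1<\dots<y_m<y_1+L\}$. We extend $y\in\cA$ to all integer labels by $y_{i+m}=y_i+L$. For an $L$-periodic potential, $W^{\cA}$ denotes the restriction of $W^V$ to paths that stay in $\cA$. Its mass is $Z^{\cA}$, and we write $Z^{\cA,0}$ if $V=0$.

Let $\vartheta(x)=-\log(1-e^{-x})$. It is decreasing, and $\int_0^\infty\vartheta=\pi^2/6<2$. Put
\[ \cE^\circ_h(y)=\sum_{1\le i<j\le m}\vartheta\Big(\frac{y_j-y_i}h\Big),\qquad \cE_h(y)=\sum_{i=1}^m\sum_{j=i+1}^\infty\vartheta\Big(\frac{y_j-y_i}h\Big). \]
The pairs with $y_j-y_i\ge d(j-i)$ contribute at most $2mh/d$ to either sum.

\begin{lemma}\label{lem:glue}
Let $h=2s/d$.
\begin{enumerate}
\item[\rm(a)] If all gaps of $x$ are at least $d$, then $Z_s^0(x,y)\ge e^{-\cE_h^\circ(y)}\prod p_s(x_i,y_i)$. Equality holds if all gaps equal $d$.
\item[\rm(b)] If $L=md$, $x,y\in\cA$, and $x_{i+1}-x_i\ge d/2$ for all $i\in\mathbb Z$, then $Z_{s/4}^{\cA,0}(x,y)\ge e^{-\cE_h(y)}\prod p_{s/4}(x_i,y_i)$.
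\end{enumerate}
\end{lemma}

\begin{proof}
After division by the Gaussian factors, the left-hand sides are probabilities that all gaps between independent bridges stay positive. Each gap is a linear interpolation plus a process that does not depend on $x,y$. So these probabilities increase with the gaps of $x$ and $y$. For equally spaced $x$, part (a) is the Vandermonde formula for $\det(e^{x_iy_j/2s})$, as in \cite{Jo}.

In (b) we decrease the gaps of $x$ to $d/2$ and halve those of $y$. By Brownian scaling it remains to treat time $s$, with all gaps of $x$ equal to $d$. By the reflection principle the probability is
\[ \sum_\sigma\sgn(\sigma)\,e^{-(|\sigma x-y|^2-|x-y|^2)/4s}=\sum_\sigma\sgn(\sigma)\prod_{\alpha\in N(\sigma)}e^{-\alpha(y)/h}. \]
Here $\sigma$ runs over the affine Weyl group, and $N(\sigma)$ is the set of positive roots $\alpha(y)=y_j-y_i$ whose hyperplanes separate $\cA$ from $\sigma\cA$. The equality holds because each reflection along a minimal gallery increases the squared distance by $2d\alpha(y)$. By Macdonald's identity \cite{Mac} the sum equals
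\[ \prod_{l\ge1}(1-e^{-lL/h})^{m-1}\prod_{\alpha>0}(1-e^{-\alpha(y)/h}), \]
where the roots have $1\le i\le m$, $j>i$ and $j\not\equiv i\bmod m$. This is at least $e^{-\cE_h(y)}$.
\end{proof}

\subsection{The stationary process}

In the rest of this section we fix $d,v>0$ and write $E=E(d,v)=u+i\omega_0$ and $\gamma=\gamma(E)$. We take a typical sequence $V_m$ and lengths $L=md+o(m)$. We work with the $L$-periodic extension of $V_m|_{[0,L)}$. Constants depend only on $d,v,\varphi$ and the law of $V$, and $m$ is large.

Let $\cD(z)$ be the trace of the monodromy matrix. It equals $\varrho+1/\varrho$, where $\varrho=\psi_-(L,z)/\psi_-(0,z)$. By typicality and locality,
\begin{equation}\label{disc}
\log\cD(z)=-Lw(z)+o(L)\quad\text{locally uniformly in }\mathbb C\setminus[0,\infty).
\end{equation}
Since $k(E)=1/d$, we can choose $E_m=u_m+i\omega_0\to E$ with $\Im\log\cD(E_m)=-\pi m$. Define $\zeta>1$ by $\zeta+1/\zeta=|\cD(E_m)|$, and put
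\[ \mu=(-1)^{m-1}\zeta,\qquad q(z)=\frac{\cD(z)}{\cD(E_m)},\qquad g(x)=\log\Big|\frac{\psi_-(x,E_m)}{\psi_-(0,E_m)}\Big| . \]
Then $g(x+L)=g(x)+\log\zeta$ and $g(x)=\gamma x+o(m+|x|)$.

Let $H_\mu$ be the operator $H$ on functions with $f(x+L)=\mu f(x)$. We have $\mu+1/\mu=-\cD(E_m)$. So the eigenvalues of $H_\mu$ are the zeros of $1+q$, with multiplicity.

\begin{lemma}\label{lem:spec}
On the line $\Re z=u_m$ we have $|1+q|\ge c\max(1,|q|)$. Exactly $m$ eigenvalues lie to the left of this line. Their sum is
\begin{equation}\label{energy}
\Lambda=m\big(\cL(d,v)-\gamma v\big)+o(m).
\end{equation}
\end{lemma}

\begin{proof}
The function $\cD$ has order $1/2$ and its zeros $\lambda_l$ are non-negative. Thus $|q(z)|=\prod|\lambda_l-z|/|\lambda_l-E_m|$. It follows that $|q|$ increases with $|\Im z|$ on the line, and that $|q|>1$ if $\Re z\le u_m$ and $|z|>|E_m|$.

Near $E_m$, by (\ref{disc}) and (\ref{CR}), the derivative of $\log|q|$ along the line is at least $cL$, and that of $\arg q$ is $O(L)$. So $q$ is close to $1$ wherever $|q|$ is sufficiently close to $1$. This proves the first claim.

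The boundary of $\{\Re z<u_m,\ |z|<2|E|\}$ consists of the segment from $\overline E_m$ to $E_m$, on which $|q|\le1$, and an arc $\Gamma$ from $E_m$ to $\overline E_m$, on which $|q|\ge1$. Away from the endpoints, $q$ is exponentially large on $\Gamma$, because a bounded interval contains at least $cL$ of the $\lambda_l$.

The principal logarithms of $1+q$ on the segment and of $1+1/q$ on $\Gamma$ are bounded, and both equal $\log2$ at the endpoints. Hence the number of enclosed zeros is $\frac1{2\pi i}\int_\Gamma d\log\cD=m$. Integrating the bounded logarithms by parts, we find that the sum of these zeros is
\begin{align*}
\frac1{2\pi i}\int_\Gamma z\,d\log\cD+O(1)&=\frac L\pi\Im\int_{-1}^Ezw'(z)\,dz+o(L)\\
&=L\Big(\frac ud-\frac{\gamma v}d-\Phi(E)\Big)+o(L).
\end{align*}
This is (\ref{energy}).
\end{proof}

Let $K$ be the Riesz projection for these $m$ eigenvalues. The relabeling $\varsigma y=(y_2,\dots,y_{m+1})$ acts on $\cA$, with fundamental domain $\cA\cap[0,L)^m$. By the reflection principle, the $m$th exterior power of $e^{-tH_\mu}$ is the operator with kernel $Z_t^{\cA}$, acting on functions with $\Psi(\varsigma y)=\zeta\Psi(y)$. The sign in $\mu$ cancels the sign of the cyclic permutation.

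This kernel is positive. By the Perron-Frobenius theorem, the leading eigenvalue $e^{-t\Lambda}$ has positive left and right eigenfunctions, and
\begin{equation}\label{PsiK}
\Psi_L(y)\Psi_R(y')=\det\big(K(y_i',y_j)\big).
\end{equation}
We obtain a stationary Markov process of $m$ points on $\R/L\mathbb Z$. With $y(0)$ in the fundamental domain, its law on $[0,\ell]$ is
\begin{equation}\label{ref}
\bP=e^{\ell\Lambda}\,\Psi_L(y)\,W^{\cA}_\ell(y,y';\cdot)\,\Psi_R(y')\,dy\,dy'.
\end{equation}
By the Eynard-Mehta theorem \cite{EM} it is determinantal in space and time. The kernel between times $t_0$ and $t_0+t$ is $\cK_t=e^{-t(H_\mu-u_m)}(K-1_{t>0})$. If $G_\mu$ is the Green function of $H_\mu$, then
\begin{equation}\label{fourier}
\int_\R\cK_t\,e^{it\omega}\,dt=-G_\mu(u_m+i\omega).
\end{equation}

\subsection{Bounds for the kernel}

Let $|x-y|_L$ be the distance modulo $L$, and put $\kappa(\omega)=\big||\omega|-\omega_0\big|\,(1+|\omega|)^{-1/2}$.

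\begin{lemma}\label{lem:kernel}
For all real $x,y,\omega$,
\begin{align}
|G_\mu(x,y;u_m+i\omega)|&\le C(1+|\omega|)^{-1/2}\,e^{g(x)-g(y)}\,e^{-c\kappa(\omega)|x-y|_L},\label{Gbound}\\
|K(x,y)|&\le C\,e^{g(x)-g(y)}\,(1+|x-y|_L)^{-1}.\label{Kbound}
\end{align}
Moreover $K(x,y)-K_E(y,x)\to0$, uniformly for bounded $x-y$ and $x\in[\sqrt m,L-\sqrt m]$. Here $K_E$ is formed with $V_m$.
\end{lemma}

\begin{proof}
Let $x^+=\max(x,y)$ and $x^-=\min(x,y)$. Checking the boundary condition and the jump of the derivative gives, for $|x-y|\le L$,
\begin{equation}\label{Gmu}
G_\mu(x,y;z)=\frac{S(x^-+L,x^+;z)+\mu^{\sgn(x-y)}S(x^+,x^-;z)}{\cD(z)+\cD(E_m)} .
\end{equation}
For (\ref{Gbound}) we may assume $r=x-y\in[0,L]$ and $z=u_m+i\omega$ with $\omega\ge0$.

As a function of $z$, $S(x,y;z)$ has order $1/2$. Its zeros are the Dirichlet eigenvalues $\lambda_l\in(\pi l/r)^2+[0,V_0]$ of $[y,x]$. Therefore
\[ \partial_\omega\log|S(x,y;u_m+i\omega)|=\sum_l\frac\omega{(\lambda_l-u_m)^2+\omega^2}\ge0 . \]
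For $r\ge2\pi$, the terms with $(\pi l/r)^2\le1+\omega$ add up to at least $cr\omega(1+\omega)^{-3/2}$. Integration gives, for $r\ge 2\pi$,
\begin{equation}\label{mono}
\sgn(\omega-\omega_0)\,\log\Big|\frac{S(x,y;z)}{S(x,y;E_m)}\Big|\ge c\,\kappa(\omega)\,r .
\end{equation}

For $\omega\ge\omega_0$ put $\theta_\omega(x,y)=\log|\psi_-(x,z)/\psi_-(y,z)|$. Thus $\theta_{\omega_0}(x,y)=g(x)-g(y)$. We have
\[ \frac{\psi_-(y)}{\psi_-(x)}=\frac{G(x,y)}{G(x,x)},\qquad S(x,y)=G(y,y)\frac{\psi_-(x)}{\psi_-(y)}-G(x,y). \]
So (\ref{CT}) gives
\begin{equation}\label{theta}
\theta_\omega(x,y)\ge c\sqrt\omega\,r-C,\qquad |S(x,y;z)|\le C\omega^{-1/2}e^{\theta_\omega(x,y)},
\end{equation}
and the second bound is sharp up to a constant once $r$ exceeds a constant $r_0\ge2\pi$. We use (\ref{mono}) for $r\ge r_0$ and the first bound for $r<r_0$, and get
\begin{equation}\label{theta2}
\theta_\omega(x,y)\ge g(x)-g(y)+c\,\kappa(\omega)\,r-C .
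\end{equation}

If $\omega\le\omega_0$, the denominator in (\ref{Gmu}) has modulus at least $c\zeta$, by Lemma \ref{lem:spec}. By (\ref{mono}) and (\ref{theta}),
\[ |G_\mu|\le Ce^{g(y)-g(x)}+Ce^{g(x)-g(y)-c\kappa(\omega)r}. \]
If $\omega\ge\omega_0$, the denominator has modulus at least $ce^{\theta_\omega(y+L,y)}$. Then
\[ |G_\mu|\le C\omega^{-1/2}\big(e^{-\theta_\omega(x,y)}+\zeta e^{-\theta_\omega(y+L,x)}\big). \]
In both cases (\ref{Gbound}) follows from (\ref{theta}) and (\ref{theta2}).

We have $K=-\frac1{2\pi i}\oint G_\mu\,dz$ over the contour of Lemma \ref{lem:spec}. If $x-y$ is bounded, then (\ref{Gmu}) is bounded on the contour. If $|x-y|_L\ge1$, we invert (\ref{fourier}) at $t=0$ and use (\ref{Gbound}). This proves (\ref{Kbound}).

Let $x-y$ be bounded again. At interior points of $\Gamma$ we have $q\to\infty$ and $S(x^-+L,x^+)=\varrho\,G(x,y)+o(1)$. So $G_\mu-G\to0$ there. At interior points of the segment, (\ref{mono}) gives $G_\mu+1_{x\ge y}S\to0$. Since $S$ is entire, we may move its integral to $\Gamma$. Now $G(x,y)+1_{x\ge y}S(x,y)=R(y,x)$. The last claim follows by dominated convergence and locality.
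\end{proof}

\subsection{The ground states and the motion}

We call $y\in\cA$ \emph{flat} if $y_i=y_*+id+o(m)$ for $1\le i\le m$, with some $y_*=O(m)$. This is a property of sequences, and all estimates are uniform once the rates are fixed. Let $h$ be a fixed positive multiple of $m$. A flat $y$ is \emph{good} if $\cE_h(y)\le2mh/d$.

\begin{lemma}\label{lem:psi}
\begin{enumerate}
\item[\rm(a)] With probability tending to one, $y(0)$ is good, with $y_*=0$.
\item[\rm(b)] For flat $y,y'$, with $C$ independent of $h/m$,
\begin{align*}
&-\cE_h(y)-\cE_h(y')-Cmh-o(m^2)\\
&\qquad\le\log\big(\Psi_L(y)\Psi_R(y')\big)-\gamma\sum_i(y_i'-y_i)\le o(m^2).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{lem:kernel} and typicality, the mean number of points in $[0,\alpha L]$ is $\alpha L\Im w(E)/\pi+o(m)=\alpha m+o(m)$. Its variance is $O(m)$ by (\ref{Kbound}). So $y(0)$ is flat.

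Let $\varepsilon_m\to0$ slowly. The pairs with $j-i\ge\varepsilon_mm$ contribute at most $(\pi^2/6+o(1))mh/d$ to $\cE_h$. The other pairs are at distance $o(m)$. The expected contribution of such pairs is $o(m^2)$, because the two-point function is bounded.

(b) By (\ref{PsiK}), (\ref{Kbound}) and Hadamard's inequality, all $y,y'\in\cA$ satisfy
\begin{equation}\label{had}
\Psi_L(y)\Psi_R(y')\le(C\sqrt m)^m\exp\sum_i\big(g(y_i')-g(y_i)\big).
\end{equation}
This gives the upper bound.

Let $A$ be a set of good configurations in the fundamental domain, with $y_*=0$ and probability at least $1/2$. By the Cauchy-Schwarz inequality and (\ref{had}),
\[ \int_A\Psi_L\int_A\Psi_R\ge\Big(\int_A\sqrt{\Psi_L\Psi_R}\Big)^2\ge e^{-o(m^2)} . \]
Choose $l,l'\in\mathbb Z$ so that $\varsigma^lA$ and $\varsigma^{l'}A$ lie within $o(m)$ of $y$ and $y'$. Let $s=hL/(2m)$. To go from $y'$ to $z\in\varsigma^{l'}A$ in time $s/2$, we pass through a cube of side $L/(2m)$ around a nearby equally spaced configuration. Two applications of Lemma \ref{lem:glue}(b) give
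\[ Z^{\cA}_{s/2}(y',z)\ge\exp\big(-\cE_h(y')-Cmh-o(m^2)\big). \]
By the eigenvalue equation, $\Psi_R(y')$ is at least a factor of this form times $\zeta^{l'}\int_A\Psi_R$. The same holds for $\Psi_L(y)$, with $\zeta^{-l}\int_A\Psi_L$. Finally $(l'-l)\log\zeta=\gamma\sum(y_i'-y_i)+o(m^2)$.
\end{proof}

\begin{lemma}\label{lem:motion}
Let $0<\beta<d$. There is $\eta_0>0$ such that the following holds for $\ell\sim\eta m$ with $0<\eta\le\eta_0$. There is an event $\mathcal G$ with $\bP(\mathcal G)\to1$ on which
\begin{itemize}
\item $|y_i(t)-id|\le\beta m$ for $1\le i\le m$ and $0\le t\le\ell$,
\item $y(0)$ and $y(\ell)$ are good, with $y_*=0$ and $y_*=v\ell$ respectively.
\end{itemize}
For the original potential $V_m$ on the line,
\begin{equation}\label{celllower}
\iint W_\ell^{V_m}(y,y';\mathcal G)\,dy\,dy'\ge\exp\Big(-m\ell\big(\cL(d,v)+2\beta V_0/d\big)-o(m^2)\Big).
\end{equation}
The number $\eta_0$ can be chosen uniformly when $d$, $1/d$ and $v$ are bounded.
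\end{lemma}

\begin{proof}
Both ends are good with high probability, by Lemma \ref{lem:psi}(a) and stationarity. Suppose that one path leaves its corridor. By the cyclic ordering, at least $\beta m/(2d)$ paths then move by $\beta m/3$. For independent Brownian motions this has probability at most $\exp(-\beta^3m^2/(72d\eta)+o(m^2))$.

By (\ref{ref}) and (\ref{had}), the density of $\bP$ with respect to Lebesgue measure times Wiener measure is at most
\[ \exp\Big(m\ell\cL(d,v)+(\gamma+1)\sum|y_i(\ell)-y_i(0)|+o(m^2)\Big). \]
Its $L^2$ norm is at most $e^{C\eta m^2}$, where $C$ is uniform in the stated range. The Cauchy-Schwarz inequality proves the first item for small $\eta$.

Now let $v'>v$. Let $\bP'$ be the process with velocity $v'$ on the same circle, and let $\gamma'>\gamma$ be its exponent. Consider the event that both ends are good, for a parameter $h'$, and that $\sum(y_i(\ell)-y_i(0))\ge v'm\ell$. There (\ref{energy}) and Lemma \ref{lem:psi}(b) give
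\[ \log\frac{d\bP}{d\bP'}\le-m\ell\big[\cL(d,v')-\cL(d,v)-\gamma(v'-v)\big]+Cmh'+o(m^2). \]
The bracket is positive by Lemma \ref{lem:L}. Taking $h'/m$ small, we see that the event has vanishing probability. The same argument applies to $0<v'<v$. Hence $y(\ell)$ has $y_*=v\ell$.

Finally, (\ref{celllower}) follows from (\ref{ref}), (\ref{energy}) and the upper bound in Lemma \ref{lem:psi}(b). On $\mathcal G$ at most $2\beta m/d+o(m)$ paths leave $[0,L)$, which accounts for the change of potential.
\end{proof}

\subsection{Concentration of local statistics}

\begin{lemma}\label{lem:conc}
For $\varepsilon>0$ there is $c_0>0$ with the following property. If $\ell\sim\eta m$ for some $\eta>0$, and $m$ is large, then for every measurable $\chi$ with $|\chi|\le1$,
\[ \bP\Big(\int_0^\ell\!\!\int_0^L\chi(t,x)\big(M(t,x)-\bE M(t,x)\big)\,dx\,dt\ge\varepsilon m\ell\Big)\le e^{-c_0m\ell}. \]
The constant $c_0$ does not depend on $\eta$.
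\end{lemma}

\begin{proof}
\emph{Step 1: a sparse grid.} Let $N$ be large, $N'\in[N,2N]$, $x_0\in[0,N)$ and $t_0\in[0,N')$. The \emph{sites} are the points $(t_0+jN',x_0+lN)$ in $[0,\ell]\times[0,L-N]$. Say that there are $n_t$ times and $n_x$ positions. A site carries the window $I_l=x_0+lN+[-R_0,R_0]$.

We conjugate the space-time kernel by $e^g$, which changes no determinant. We view it as an operator on the direct sum, over the sites, of the spaces $L^2(I_l)$. Write it as $\cK^{(0)}+\cK^{(1)}+\cK^{(2)}$. Here $\cK^{(0)}$ consists of the diagonal blocks, $\cK^{(1)}$ of the blocks between different windows, and $\cK^{(2)}$ of those between different times in one window. We claim that for each $x_0$ there is an $N'$ such that, for all $t_0$,
\begin{equation}\label{trace}
\|\cK^{(1)}+\cK^{(2)}\|_1\le\delta_N\,n_tn_x,\qquad\delta_N\to0\text{ as }N\to\infty .
\end{equation}

By (\ref{fourier}), $\cK^{(1)}$ is an integral over $\omega$ of tensor products. One factor is a rank one matrix in time, of trace norm $n_t$. The other is the part of $G_\mu(u_m+i\omega)$ between different windows. Each block row of the latter has rank at most two, since its range consists of solutions of a second order equation. So its trace norm is at most $\sqrt2$ times its Hilbert-Schmidt norm. By (\ref{Gbound}),
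\[ \|\cK^{(1)}\|_1\le Cn_tn_x\int_\R\big(e^{cN\kappa(\omega)}-1\big)^{-1/2}\,d\omega . \]
The integral tends to zero as $N\to\infty$.

Within one window the conjugation is by bounded functions, so we may ignore it. Put
\[ e_l(t)=\iint_{I_l\times I_l}\big(|\cK_t|^2+|\partial_x\cK_t|^2\big)\,dx\,dy . \]
By Plancherel's theorem and (\ref{Gbound}), the integral of $|\cK_t(x,y)|^2$ over $t\in\R$ and over a slightly larger window is bounded. For $t\ne0$ the kernel solves a heat equation in $(t,x)$ with bounded potential. Caccioppoli's inequality therefore gives $\int_{|t|\ge2}e_l(t)\,dt\le C$. It follows that the mean of $\sum_{j\ne0}e_l(jN')$ over $N'\in[N,2N]$ is at most $C/N$.

The embedding of $H^1(I_l)$ in $L^2(I_l)$ is Hilbert-Schmidt. Hence
\[ \|\cK^{(2)}\|_1\le Cn_t\sum_l\Big(\sum_{j\ne0}e_l(jN')\Big)^{1/2}\le Cn_tn_xN^{-1/2} \]
for a suitable $N'$. This proves (\ref{trace}).

\emph{Step 2: approximate independence.} Let $M_\sigma$ be the value of $M$ at the site $\sigma$, and let $m_\sigma=\bE M_\sigma$. Let $\mathsf f$ be multiplication by the translates of $e^{-\varphi}-1$. By Jensen's inequality $m_\sigma\ge c$. The blocks of $I+\mathsf f\cK^{(0)}$ thus have determinants bounded below, and the blocks of $\cK^{(0)}$ have bounded kernels. By Carleman's inequality \cite{Sim}, $(I+\mathsf f\cK^{(0)})^{-1}$ is bounded. So
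\[ B=(I+\mathsf f\cK^{(0)})^{-1}\,\mathsf f\,(\cK^{(1)}+\cK^{(2)})\quad\text{satisfies}\quad\|B\|_1\le C\delta_Nn_tn_x . \]

For complex numbers $z_\sigma$ put $F(z)=\det(I+zB)$, where $z$ multiplies the block row $\sigma$ by $z_\sigma$. If $z$ is the indicator of a set of sites, then $F(z)$ is the expectation of the product of $M_\sigma/m_\sigma$ over that set.

Let $|\theta_\sigma|\le1$. Then $\bE\prod(1+\theta_\sigma(M_\sigma-m_\sigma))$ is obtained from $F$ by applying, in each variable, the functional $f\mapsto f(0)+\theta_\sigma m_\sigma(f(1)-f(0))$. By Cauchy's formula this is integration against a measure on $|z_\sigma|=r$ of total variation at most $1+1/(r-1)$. On that torus $|F|\le e^{r\|B\|_1}$. With $r=\delta_N^{-1/2}$ we get
\begin{equation}\label{indep}
\bE\prod_\sigma\big(1+\theta_\sigma(M_\sigma-m_\sigma)\big)\le\exp\big(C\delta_N^{1/2}n_tn_x\big).
\end{equation}

\emph{Step 3.} Let $Y$ be the integral in the lemma, without the negligible strip $x>L-N$. It is the average over $x_0$ and $t_0$ of $NN'\sum\chi(\sigma)(M_\sigma-m_\sigma)$. We have $n_tn_x\le2dm\ell/N^2$, and $e^x\le(1+x)e^{x^2}$ for $|x|\le1/2$. So Jensen's inequality and (\ref{indep}) give, for $0<\theta\le1/4$,
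\[ \bE\,e^{\theta Y/N^2}\le\exp\big(C(\theta^2+\delta_N^{1/2})\,m\ell/N^2\big). \]
We choose $\theta$ small in terms of $\varepsilon$, then $N$ large, and apply Markov's inequality.
\end{proof}

\section{The estimate for one cell}

We return to the line. Consider $m$ paths during a time $\ell\sim\eta m$. For $d\ge0$ and $v\in\R$ let
\[ \mathcal T_\delta=\big\{|x_i(t)-id-vt|\le\delta m\ \text{ for all }i\le m,\ t\le\ell\big\}. \]
For $d>0$, $E=E(d,v)$ and a measurable function $\chi$ with $|\chi|\le1$, put
\begin{equation}\label{Y}
Y=\int_0^\ell Y_t\,dt,\qquad Y_t=\int_{vt}^{vt+md}\chi(t,x)\big(M(t,x)-F_E(x)\big)\,dx .
\end{equation}
We write $\Delta$ for the Vandermonde determinant. We will use the Harish-Chandra-Itzykson-Zuber formula in the form
\begin{equation}\label{HCIZ}
\frac{Z_s^0(x,y)}{\Delta(x)}=c_{m,s}\,\Delta(y)\int_{U(m)}e^{-\Tr(x-UyU^*)^2/4s}\,dU .
\end{equation}

\begin{proposition}\label{prop:cell}
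Fix $d\ge0$, $v\in\R$ and $\varepsilon>0$. There is $c_1>0$ with the following property. For every $\varepsilon'>0$ and every sufficiently small $\eta$ there is $\delta>0$ such that, for every typical sequence and all large $m$,
\begin{align}
\sup_xQ_x(\mathcal T_\delta)&\le\exp\big(-m\ell\,[\min(\cL(d,v),1/\varepsilon')-\varepsilon']\big),\label{up1}\\
\sup_{x,\chi}Q_x\big(\mathcal T_\delta\cap\{Y\ge\varepsilon m\ell\}\big)&\le\exp\big(-m\ell\,[\cL(d,v)+c_1-\varepsilon']\big)\quad\text{if }d>0.\label{up2}
\end{align}
\end{proposition}

\begin{proof}
\emph{Case $d=0$.} We drop the potential and remove the velocity by Girsanov's formula, at a cost of at most $e^{|v|\delta m^2}$. The paths are then confined to an interval of length $2\delta m$. The first $m$ Dirichlet eigenvalues of that interval add up to at least $\pi^2m/(12\delta^2)$. This bounds the $L^2$ norm of the semigroup. After one unit of time the density of the paths is at most $1$, so passing from this norm to $Q_x$ costs $e^{O(m\log m)}$. This proves (\ref{up1}) for small $\delta$.

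For $d>0$ it suffices to prove the bounds for an arbitrary sequence $\delta=\delta_m\to0$. Indeed, typicality consists of countably many limits. So counterexamples for $\delta=1,\frac12,\frac13,\dots$ could be combined into one typical subsequence.

\emph{Case $d>0$, $v\ne0$.} By reflection we may assume $v>0$. We use section 3 with $L=md+3\delta m$. On $\mathcal T_\delta$ the configuration stays in $\cA$ and is flat. At most $v\ell/d+o(m)$ paths leave $[0,L)$. So making the potential periodic changes the weight by a factor of at most $e^{C\eta m\ell}$.

Let $s$ be a small fixed multiple of $\ell$, and $h=2sm/L$. Denote the positions at the times $0,s,\ell-s,\ell$ by $x,y,y',x'$. Let $x^0_i=iL/m$. Then $x_i-x_i^0=o(m)$, and so
\[ \Delta(x)/\Delta(x^0)\le\prod_{i<j}\big(1+o(m)/(j-i)\big)=e^{o(m^2)} . \]
Replacing $x$ by $x^0$ changes the exponent in (\ref{HCIZ}) by $o(m^2)$. By Lemma \ref{lem:glue}(a),
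\[ Z_s^0(x,y)\le e^{-\cE_h^\circ(y)+o(m^2)}\le e^{-\cE_h(y)+Cms+o(m^2)} . \]
The second step holds because $y_j-y_i\ge d(j-i)$ for $i\le m<j$, by the choice of $L$. The same bound holds for $Z_s^0(y',x')$, with $\cE_h(y')$. Lemma \ref{lem:psi}(b) now gives
\[ Z_s^0(x,y)\,Z_s^0(y',x')\le\Psi_L(y)\Psi_R(y')\exp\big(-\gamma vm\ell+Cms+o(m^2)\big). \]

We integrate over $y,y',x'$. The range of $y$ covers the fundamental domain $O(m)$ times. Let $\mathcal B$ be any event for the points on the circle during $[s,\ell-s]$. By (\ref{ref}) and (\ref{energy}),
\[ Q_x(\mathcal T_\delta\cap\mathcal B)\le\bP(\mathcal B)\exp\big(-m\ell\cL(d,v)+C\eta m\ell+Cms+o(m^2)\big). \]
This proves (\ref{up1}).

For (\ref{up2}) we restrict the integral (\ref{Y}) to $[s,\ell-s]\times[0,L]$. We compute $M$ from the periodic configuration, and replace $F_E$ by $\bE M$ using Lemma \ref{lem:kernel}. Together these steps change $Y$ by at most $C(ms+\eta m\ell)+o(m^2)$. This is less than $\varepsilon m\ell/2$ if $\eta$ and $s/\ell$ are small. Now Lemma \ref{lem:conc} applies.

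\emph{Case $d>0$, $v=0$.} Now $E=u$ is real. The paths stay in an interval $J$ of length $L=md+o(m)$. Let $H_J$ be the Dirichlet operator on $J$. Let $\mathbf H$ be the second quantization of $H_J-u$ on the fermionic Fock space. The function $Y_t$ is defined for any number of points. For $\beta\ge1$ and $0\le\theta\le1$, the Feynman-Kac formula gives
\[ \int_{\mathcal T_\delta}e^{\theta Y/\beta}\,dQ_x\le\exp\Big(-um\ell+\int_0^\ell\sup\operatorname{spec}\big(-\mathbf H+\theta Y_t/\beta\big)\,dt+o(m^2)\Big). \]
By the Golden-Thompson inequality, the integrand on the right is at most
\[ \frac1\beta\log\Tr\big(e^{-\beta\mathbf H}e^{\theta Y_t}\big)=\frac1\beta\log\det\big(I+e^{-\beta(H_J-u)}\big)+\frac1\beta\log\bE_\beta\,e^{\theta Y_t}. \]
Here $\bE_\beta$ refers to the determinantal process with kernel $f_\beta(H_J)$, where $f_\beta(\lambda)=(1+e^{\beta(\lambda-u)})^{-1}$.

By typicality, the average of $f(H)(x,x)$ over $J$ tends to $\int f\,dk$ for continuous, exponentially decaying $f$. For the two analytic functions that occur here, locality allows us to replace $H_J$ by $H$ away from the ends of $J$. Put $\epsilon_\beta=\int e^{-\beta|\lambda-u|}\,dk(\lambda)$. It tends to $0$ as $\beta\to\infty$, since $k$ is continuous. The logarithm of the determinant is at most $L(\beta\Phi(u)+\epsilon_\beta)+o(L)$.

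For $0\le A,A'\le I$ we have $|\det(I-A)-\det(I-A')|\le\|A-A'\|_1$. Also $|f_\beta-1_{(-\infty,u]}|\le e^{-\beta|\lambda-u|}$. Hence $|\bE_\beta Y_t|\le C\epsilon_\beta L+o(L)$.

We now use a theorem of Pemantle and Peres \cite[\S3]{PP}. Consider a determinantal process with Hermitian kernel and mean number of points $\nu$, and a functional $f$ that changes by at most $1$ when a point is added. Then $f$ exceeds its mean by $x$ with probability at most $3\exp(-x^2/(16(x+2\nu)))$. Here $Y_t$ changes by at most $2R_0$, and $\nu,|Y_t|\le CL$. Therefore $\log\bE_\beta e^{\theta Y_t}\le C(\epsilon_\beta+\theta^2)L+o(L)$.

Since $u-d\Phi(u)=\cL(d,0)$, we arrive at
\[ \int_{\mathcal T_\delta}e^{\theta Y/\beta}\,dQ_x\le\exp\big(-m\ell\,[\cL(d,0)-C(\epsilon_\beta+\theta^2)/\beta]+o(m^2)\big). \]
Taking $\theta=0$ and $\beta$ large gives (\ref{up1}). Taking $\theta$ small in terms of $\varepsilon$, and then $\beta$ large, gives (\ref{up2}).
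\end{proof}

\section{The limit shape}

Let $\mathbb P_{n,\tau}$ be defined as in (\ref{model}), with the potential acting only during $[n\tau,n(T-\tau)]$. Then
\begin{equation}\label{layers}
d\mathbb P_n/d\mathbb P_{n,\tau}\le e^{2V_0\tau n^2}.
\end{equation}
By (\ref{HCIZ}), the restriction of $\mathbb P_{n,\tau}$ to this time interval is proportional to
\[ \cW_{n,\tau}=e^{-n^2B^n_\tau(a^n,y/n)}\,W^V_{n(T-2\tau)}(y,y';\cdot)\,e^{-n^2B_\tau^n(b^n,y'/n)}\,dy\,dy', \]
where
\[ e^{-n^2B_\tau^n(a^n,Y)}=\Delta(Y)\,e^{-n\sum Y_i^2/4\tau}\int_{U(n)}e^{n\Tr(a^nUYU^*)/2\tau}\,dU . \]
By continuity this holds also when starting points or endpoints coincide.

\begin{lemma}\label{lem:B}
\begin{enumerate}
\item[\rm(a)] If $Y^n\to Y$ in $L^1$, then $\liminf B_\tau^n(a^n,Y^n)\ge B_\tau(a,Y)$. The function $B_\tau(a,\cdot)$ is convex and bounded below.
\item[\rm(b)] Under $\mathbb P_n$ and $\mathbb P_{n,\tau}$, the laws of $X_n$ are exponentially tight at speed $n^2$.
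\end{enumerate}
\end{lemma}

\begin{proof}
(a) The term with the unitary integral converges, and it is $O(\|Y\|_{L^1})$. The rest is a double sum of the kernel $(x^2+y^2)/8\tau-\frac12\log|x-y|$, which is bounded below and grows quadratically. Truncating this kernel from above gives the inequality. Boundedness from below follows as well.

If $B_\tau(a,Y)<\infty$, let $Y^n$ consist of the averages of $Y$ over the intervals $(\frac{i-1}n,\frac in]$. By Jensen's inequality $B_\tau^n(a^n,Y^n)\to B_\tau(a,Y)$. The map $Y\mapsto Y^n$ is linear, and $Z_s^0(x,\cdot)$ is log-concave by Pr\'ekopa's theorem. So $B_\tau(a,\cdot)$ is convex.

(b) The densities with respect to $\mathbb P_n^0$ are at most $e^{V_0Tn^2}$, so we may take $V=0$. Condition a Hermitian Brownian motion on its final spectrum, as in \cite{Kos}. This represents $X_n(t)$ as the spectrum of $(1-t/T)a^n+(t/T)Ub^nU^*+\mathsf B(t)$. Here $U$ is a random unitary matrix, and $\mathsf B$ is a Hermitian Brownian bridge with variance $2/n$ per coordinate and unit time.

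By the Hoffman-Wielandt inequality and Gaussian concentration, the norm of $X_n$ in $C^{1/3}([0,T];L^2)$ exceeds a large number $x$ with probability at most $e^{-cx^2n^2}$. Sets of profiles that are bounded in $L^2$ are relatively compact in $L^1$. The Arzel\`a-Ascoli theorem completes the proof.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
For $X\in\cX$,
\[ \lim_{\delta\to0}\limsup_{n\to\infty}n^{-2}\log\cW_{n,\tau}\Big(\sup_{\tau\le t\le T-\tau}\|X_n(t)-X(t)\|_{L^1}<\delta\Big)\le-S_\tau(X). \]
\end{lemma}

\begin{proof}
Call the event $\mathcal N_\delta$. The range of $y$ has volume $e^{O(n\log n)}$. By Lemma \ref{lem:B}(a), it suffices to show that $\sup_yQ_y(\mathcal N_\delta)$ has exponent at most $-\mathcal S_{\tau,T-\tau}(X)$.

For a step function $f(t,\alpha)$ and independent Brownian motions, the expectation of $\exp(n^2\iint f\,\partial_tX_n)$ is $\exp(n^2\iint f^2+o(n^2))$. So the exponent is at most $-\sup_f\iint(f\,\partial_tX-f^2)$. This is $-\infty$ unless $\partial_tX\in L^2$, which we now assume.

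Almost every $(t_0,\alpha_0)$ is a Lebesgue point of $\partial_tX$, with value $v$, at which $X(t_0,\cdot)$ has a derivative $d\ge0$. Put $A(t,\alpha)=X(t_0,\alpha_0)+v(t-t_0)+d(\alpha-\alpha_0)$. Then
\[ \sup_{|t-t_0|\le2r}\int_{|\alpha-\alpha_0|\le2r}|X-A|\,d\alpha=o(r^2)\quad\text{as }r\to0 . \]
Since $X_n$ is monotone in $\alpha$, it follows that on $\mathcal N_\delta$ with $\delta=o(r^2)$,
\begin{equation}\label{tube}
|X_n-A|=o(r)\quad\text{for }|t-t_0|\le r,\ |\alpha-\alpha_0|\le r .
\end{equation}

A \emph{cell} is a rectangle with sides $\eta r$ in $t$ and $r$ in $\alpha$. It corresponds to $m\sim nr$ consecutive paths during a time $\ell\sim\eta m$. Fix $\varepsilon'>0$ and put $\cL'=\min(\cL,1/\varepsilon')$. At almost every point, choose $\eta$ as in Proposition \ref{prop:cell}. All small cells centered at the point then have two properties. By (\ref{tube}), for small $\delta$ the event $\mathcal N_\delta$ forces the paths of the cell into a translate of the tube of that proposition. Moreover, the mean of $\cL'(\partial_\alpha X,\partial_tX)$ over the cell is at most $\cL'(d,v)+\varepsilon'$.

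By Vitali's covering theorem, finitely many disjoint cells of this kind cover $(\tau,T-\tau)\times(0,1)$ up to area $\varepsilon'^2$. We keep only the potential, the tube condition and the non-intersection condition within each cell. This increases the weight.

A cell with the latest starting time involves Brownian increments on which no other cell depends. Integrating out the cells in this order, we bound $Q_y(\mathcal N_\delta)$ by the product of the bounds (\ref{up1}). Its exponent is at most $-\iint\cL'+C\varepsilon'$. We let $\varepsilon'\to0$.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lem:lower}
The total mass satisfies $\liminf n^{-2}\log|\cW_{n,\tau}|\ge-\inf_{\cX}S_\tau$.
\end{lemma}

\begin{proof}
Let $S_\tau(X)<\infty$. We first reduce to the case that $X$ is smooth on $[\tau,T-\tau]\times[0,1]$, with $\partial_\alpha X>0$.

For $|\theta|<1$ consider $X(t,(1-2\epsilon)\alpha+\epsilon+\epsilon\theta)+\epsilon\alpha$. Its value of $S_\tau$ is at most $S_\tau(X)+o(1)$ as $\epsilon\to0$, uniformly in $\theta$. This follows from Lemma \ref{lem:L} and dominated convergence. We average over $\theta$ with a smooth compactly supported density. The bound persists by convexity, since the singular part of the $\alpha$-derivative can only increase $d$, and $\cL$ is non-increasing in $d$. The result is an $H^1$ function of $t$ with values in the smooth functions, and its $\alpha$-derivative is at least $\epsilon$. Mollifying it in $t$ changes $S_\tau$ as little as we wish.

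Put $d_0=\frac12\min\partial_\alpha X$. Below, $C$ depends only on $X$, $T$ and $V_0$. Take small $\beta$ and $\epsilon$, and $r\le\epsilon$ with $1/r\in\mathbb N$. Take $\eta\le1$ small enough for Lemma \ref{lem:motion}, such that $(1+2\epsilon)\eta r$ divides $T-2\tau$. Put
\[ \ell=\eta rn,\qquad s=\epsilon\ell,\qquad t_j=\tau+j(1+2\epsilon)\eta r . \]

We divide the paths into $1/r$ consecutive groups of size $m=nr+O(1)$. For the group $l\ge0$ and the time $t_j$, let
\[ d_{jl}=\frac{X(t_j,(l+1)r)-X(t_j,lr)}r-4\beta\ge d_0 , \]
and choose $v_{jl}\ne0$ within $r$ of $\partial_tX(t_j,lr)$. Let $x^j\in\R^n$ be the configuration in which the $i$th point of group $l$ is at $nX(t_j,lr)+2\beta m+id_{jl}$.

We keep only the following paths. At each time $nt_j$ all points are within $d_0/4$ of $x^j$. During $[nt_j+s,nt_j+s+\ell]$ each group realizes the event $\mathcal G$ of Lemma \ref{lem:motion}, with slope $(d_{jl},v_{jl})$ and $h=4s/d_0$, translated to its position in $x^j$. Negative velocities are obtained by reflection. The corridors of different groups are disjoint. So the weight of these stretches is at least the product of the bounds (\ref{celllower}).

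It remains to weigh the stretches of length $s$ before and after the times $nt_j$. At one end of such a stretch all gaps are at least $d_0/2$. At the other end $y$, each group is good, and $y_{i'}-y_i\ge d_0(i'-i)$ for $i<i'$ in different groups. Hence $\cE_h^\circ(y)\le Cns$. Each point moves by at most $C(s+r\ell)\le Cs$. By Lemma \ref{lem:glue}(a), the stretch has weight at least $e^{-Cns-o(n^2)}$.

The first and last configurations, divided by $n$, are within $Cr$ of $X(\tau)$ and $X(T-\tau)$, and have gaps at least $d_0/(2n)$. By dominated convergence, their boundary terms tend to those of $X$ as $n\to\infty$ and then $r\to0$. The remaining factors give an exponent of at least
\[ -\sum_{j,l}\eta r^2\,\cL(d_{jl},v_{jl})-C(\beta+\epsilon). \]
This tends to $-\mathcal S_{\tau,T-\tau}(X)$ as $\beta,\epsilon\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:shape}}

By exponential tightness and Lemmas \ref{lem:upper} and \ref{lem:lower}, $n^{-2}\log|\cW_{n,\tau}|$ tends to $-\inf S_\tau$. The same holds for $V=0$. The ratio of the two masses differs from $\mathcal Z_n$ by a factor of at most $e^{2V_0\tau n^2}$. This proves the statement about $\mathcal Z_n$.

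By the two lemmas and (\ref{layers}), for all $X\in\cX$ and all $\tau$,
\[ \lim_{\delta\to0}\limsup_{n\to\infty}n^{-2}\log\mathbb P_n(\|X_n-X\|<\delta)\le-S_\tau(X)+\inf S_\tau+2V_0\tau . \]
So the left-hand side is at most $-I(X)$. It is $-\infty$ if $X$ has the wrong boundary values. By exponential tightness, $I$ has a zero, and every closed set without zeros has probability at most $e^{-cn^2}$.

Let $X$ and $X'$ be zeros of $I$. Both have finite action away from $t=0$ and $t=T$. Write $\nabla=(\partial_\alpha,\partial_t)$. By the convexity of $B_\tau$,
\begin{align*}
&\int_\tau^{T-\tau}\!\!\int_0^1\Big[\frac{\cL(\nabla X)+\cL(\nabla X')}2-\cL\Big(\frac{\nabla X+\nabla X'}2\Big)\Big]\\
&\qquad\le\frac{S_\tau(X)+S_\tau(X')}2-\inf S_\tau\to0 .
\end{align*}
By strict convexity $\partial_tX=\partial_tX'$ almost everywhere. Since $X(0)=X'(0)$, we get $X=X'$. We call this zero $X_*$.

If $X\in\cX$ agrees with $X_*$ outside $[t_1,t_2]\subset(0,T)$, then
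\begin{equation}\label{localmin}
\mathcal S_{t_1,t_2}(X)-\mathcal S_{t_1,t_2}(X_*)=I(X)\ge0,
\end{equation}
with equality only for $X=X_*$. This completes the proof. \qed

\section{The kernel}

We now prove Theorem \ref{thm:local}. Fix $\varepsilon>0$, and let $c_1$ be given by Proposition \ref{prop:cell}. Take $\varepsilon'=c_1/4$, and a corresponding pair $\eta,\delta$. We may decrease $\delta$ further.

Let $A$ be the affine approximation of $X_*$ at the regular point, as in (\ref{tube}). The square in the theorem lies in the image, under $(t,\alpha)\mapsto(t,A(t,\alpha))$, of the rectangle
\[ |t-t_0|\le r,\qquad |\alpha-\alpha_0|\le(1+|v|)r/d . \]
We cover this rectangle by finitely many cells of the same width in $\alpha$, with total area at most $Cr^2$. Here $C$ depends only on $d$ and $v$. Let $\chi$ be the sign of $\mathbb E_nM-F_E$ on the square dilated by $n$, and $0$ elsewhere.

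Let $\mathcal C$ be one of these cells. Let $\widetilde Y$ be the corresponding integral (\ref{Y}), with $M$ computed from all $n$ paths. If $r$ is small and $X_n$ is close enough to $X_*$, then by (\ref{tube}) the paths of the cell lie in the tube $\mathcal T_\delta$. The other paths then affect $M$ only within $\delta m+O(1)$ of the two sides of the domain of integration. For small $\delta$ we thus have $|\widetilde Y-Y|\le\varepsilon m\ell$. Since the point is regular, for small $r$ we also have
\[ \iint_{\mathcal C}\cL(\nabla X_*)\le\big(\cL(d,v)+\varepsilon'\big)|\mathcal C| . \]

We repeat the proof of Lemma \ref{lem:upper} for the event that $X_n$ is close to $X_*$ and $\widetilde Y\ge2\varepsilon m\ell$. On $\mathcal C$ we use (\ref{up2}). We apply Vitali's theorem to the complement of $\mathcal C$, with an arbitrarily small error. The resulting exponent is at most $-S_\tau(X_*)-c_1|\mathcal C|/2$.

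By Lemma \ref{lem:lower} and (\ref{layers}), the exponent under $\mathbb P_n$ is at most $2V_0\tau-c_1|\mathcal C|/2$. This is negative for small $\tau$. Together with Theorem \ref{thm:shape} it gives $\mathbb P_n(\widetilde Y\ge2\varepsilon m\ell)\to0$.

Since $\widetilde Y=O(n^2)$, we obtain $\limsup n^{-2}\,\mathbb E_n\widetilde Y\le2\varepsilon|\mathcal C|$. By the choice of $\chi$, the sum of $n^{-2}\,\mathbb E_n\widetilde Y$ over the cells is the integral in the theorem. Its upper limit is therefore at most $2C\varepsilon r^2$ for all small $r$. As $\varepsilon$ was arbitrary, Theorem \ref{thm:local} follows. \qed

\begin{remark}
For $V=0$ the theorem gives the sine process, in the mean, at almost every point of the limit shape and for all $p$ and $q$. This is an averaged form of the bulk conjecture in \cite{DK}. The result of \cite{AH} holds at a fixed point but assumes a smooth limit shape.
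\end{remark}

\section{The pinned phase}

We finally prove Theorem \ref{thm:pin}. Write $X=X_*$. For $a=b=0$, uniqueness implies
\[ X(T-t,\alpha)=X(t,\alpha)=-X(t,1-\alpha). \]
In particular $X\ge0$ for $\alpha>1/2$.

\begin{lemma}\label{lem:plane}
For almost every $\alpha>1/2$, the function $X(\cdot,\alpha)$ is non-decreasing on $[0,T/2]$.
\end{lemma}

\begin{proof}
We use a version of the moving plane method. Fix $t_1<T/2$ and $\epsilon>0$. For $t\le t_1$ and $1/2<\alpha<1-\epsilon$, consider the two numbers
\[ X(t,\alpha)\qquad\text{and}\qquad X(2t_1-t,\alpha+\epsilon)+\epsilon . \]
We modify $X$ so that the first becomes their minimum and the second their maximum.

The new function is still non-decreasing in $\alpha$, because the minimum is non-negative. Nothing changes at $t=t_1$. Nothing changes for $t$ near $0$ either, since $X(t,\alpha)\to0$ uniformly for $1/2<\alpha<1-\epsilon$. So the new function belongs to $\cX$ and agrees with $X$ near both ends.

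The gradients have only been exchanged, up to the sign of the velocity. The action is therefore unchanged, and by (\ref{localmin}) the modification is trivial. Letting $\epsilon\to0$ gives $X(t,\alpha)\le X(2t_1-t,\alpha)$ for almost every $\alpha>1/2$.
\end{proof}

Suppose that $\partial_tX\ne0$ almost everywhere in $\Sigma_s=\{|t-T/2|<s\}$ for some $s$, and so for all smaller $s$. Put $f=\arctan$ and $\phi(t)=(1-|t-T/2|/s)_+$, and consider
\[ X^\delta=X-\delta\,\phi(t)f(X),\qquad 0\le\delta\le1/2 . \]
Its action on $\Sigma_s$ is finite. Write $(d,v)=\nabla X$. Then $\cL(\nabla X^\delta)$ is convex in $\delta$. By Lemma \ref{lem:plane} and the symmetries, $v\,\phi'f(X)\ge0$. So the derivative at $\delta=0$ is
\[ -\phi f'(X)\,\big(d\,\partial_d\cL+v\,\partial_v\cL\big)-\frac1s\,|f(X)|\,|\partial_v\cL| . \]

By convexity and Lemma \ref{lem:L}(a),
\[ -(d\,\partial_d\cL+v\,\partial_v\cL)\le2\cL(d/2,v/2)\le8\cL(d,v)+2V_0 . \]
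Now (\ref{localmin}), monotone convergence and Lemma \ref{lem:L}(c) give
\begin{equation}\label{contra}
\frac1s\iint_{\Sigma_s}|f(X)|\,\gamma(E(d,0))\le\iint_{\Sigma_s}\big(8\cL(\nabla X)+2V_0\big)\to0\quad\text{as }s\to0 .
\end{equation}

We show that the left-hand side stays bounded below. Put $U(t)=\int_0^1\cL(\partial_\alpha X(T/2+t,\alpha),0)\,d\alpha$. Compare $X$ with the function that is frozen at the profile $X(T/2\pm s)$ throughout $\Sigma_s$. Since $\cL(d,v)\ge\cL(d,0)$, this gives $\int_0^sU\le sU(s)$. Hence $s^{-1}\int_0^sU$ is non-decreasing, and so it is bounded as $s\to0$.

Thus $\int_0^1d^{-2}\,d\alpha\le C$ for at least half of the times in $\Sigma_s$. At such a time, H\"older's inequality gives $X\ge\int_{1/2}^{3/4}\partial_\alpha X\ge c$ for $\alpha>3/4$. We also have $\int_{3/4}^{7/8}\partial_\alpha X\le8\|X\|$. So $d$ lies in a fixed compact subset of $(0,\infty)$ for half of the labels in $(3/4,7/8)$. For those labels $\gamma(E(d,0))\ge c$ by hypothesis.

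The left-hand side of (\ref{contra}) is therefore bounded below by a positive constant. This contradiction proves Theorem \ref{thm:pin}. \qed

\medskip
Several questions remain. We do not know whether Theorem \ref{thm:local} holds without averaging. We also do not know the regularity of the boundary of the pinned set, or what becomes of the Airy and Pearcey kernels expected in \cite{DK} when the medium is disordered.

\begin{thebibliography}{99}\small

\bibitem{Agg} A. Aggarwal, Universality for lozenge tiling local statistics, Ann. of Math. 198 (2023).

\bibitem{AH} A. Aggarwal and J. Huang, Local statistics and concentration for non-intersecting Brownian bridges with smooth boundary data, arXiv:2308.04318.

\bibitem{BPZ} A. Bufetov, L. Petrov and P. Zografos, Domino tilings of the Aztec diamond in random environment and Schur generating functions, preprint, 2025.

\bibitem{CKP} H. Cohn, R. Kenyon and J. Propp, A variational principle for domino tilings, J. Amer. Math. Soc. 14 (2001).

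\bibitem{DK} E. Daems and A.B.J. Kuijlaars, Multiple orthogonal polynomials of mixed type and non-intersecting Brownian motions, J. Approx. Theory 146 (2007).

\bibitem{DKV} E. Daems, A.B.J. Kuijlaars and W. Veys, Asymptotics of non-intersecting Brownian motions and a $4\times4$ Riemann-Hilbert problem, J. Approx. Theory 153 (2008).

\bibitem{DeK} S. Delvaux and A.B.J. Kuijlaars, A graph-based equilibrium problem for the limiting distribution of nonintersecting Brownian motions at low temperature, Constr. Approx. 32 (2010).

\bibitem{EM} B. Eynard and M.L. Mehta, Matrices coupled in a chain I. Eigenvalue correlations, J. Phys. A 31 (1998).

\bibitem{GK} I.Ya. Goldsheid and B.A. Khoruzhenko, Eigenvalue curves of asymmetric tridiagonal random matrices, Electron. J. Probab. 5 (2000).

\bibitem{GZ} A. Guionnet and O. Zeitouni, Large deviations asymptotics for spherical integrals, J. Funct. Anal. 188 (2002); addendum, 216 (2004).

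\bibitem{HN} N. Hatano and D.R. Nelson, Vortex pinning and non-Hermitian quantum mechanics, Phys. Rev. B 56 (1997).

\bibitem{Hu} J. Huang, Edge universality for nonintersecting Brownian bridges, preprint, 2020.

\bibitem{Jo} K. Johansson, Determinantal processes with number variance saturation, Comm. Math. Phys. 252 (2004).

\bibitem{JM} R. Johnson and J. Moser, The rotation number for almost periodic potentials, Comm. Math. Phys. 84 (1982).

\bibitem{KM} S. Karlin and J. McGregor, Coincidence probabilities, Pacific J. Math. 9 (1959).

\bibitem{KO} R. Kenyon and A. Okounkov, Limit shapes and the complex Burgers equation, Acta Math. 199 (2007).

\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield, Dimers and amoebae, Ann. of Math. 163 (2006).

\bibitem{Kos} M. Kosmakov, A two-HCIZ Gaussian matrix model for non-intersecting Brownian bridges, arXiv:2510.22120.

\bibitem{Kot} S. Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators, in: Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984.

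\bibitem{Mac} I.G. Macdonald, Affine root systems and Dedekind's $\eta$-function, Invent. Math. 15 (1972).

\bibitem{Mat} A. Matytsin, On the large-$N$ limit of the Itzykson-Zuber integral, Nuclear Phys. B 411 (1994).

\bibitem{MT} Q. Moulard and F. Toninelli, Dimers with layered disorder, arXiv:2507.11964.

\bibitem{NV} D.R. Nelson and V.M. Vinokur, Boson localization and correlated pinning of superconducting vortex arrays, Phys. Rev. B 48 (1993).

\bibitem{PF} L. Pastur and A. Figotin, Spectra of Random and Almost-Periodic Operators, Springer, 1992.

\bibitem{PP} R. Pemantle and Y. Peres, Concentration of Lipschitz functionals of determinantal and other strong Rayleigh measures, Combin. Probab. Comput. 23 (2014).

\bibitem{Sim} B. Simon, Trace Ideals and Their Applications, 2nd ed., Amer. Math. Soc., 2005.

\end{thebibliography}

\end{document}
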